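\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Fast growth in the anisotropic Bernstein problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that entire anisotropic minimal graphs can grow like $r^{1+\mu}$ for every $\mu\in(0,1)$ over $\R^4$ and for every $\mu>0$ over $\R^5$, and faster than exponentially over $\R^6$. In particular, entire solutions to equations of minimal surface type need not have polynomial growth. The examples come from cones whose two sides are foliated by minimizers that may decay at different rates.
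\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the growth of entire graphs in $\R^{n+1}$ that are critical for
$$A_{\Phi}(\Sigma)=\int_{\Sigma}\Phi(\nu)\,dA,$$
where $\nu$ is the unit normal. The integrand $\Phi$ is always uniformly elliptic: it is one-homogeneous, smooth and positive away from the origin, and $\{\Phi<1\}$ is uniformly convex.

Such graphs are flat when $n\le3$, by theorems of Jenkins \cite{J} and Simon \cite{Si2}. Nonflat examples were found by Bombieri-De Giorgi-Giusti for area when $n\ge8$ \cite{BDG}, by Mooney when $n=6$ \cite{M}, and by Mooney-Yang when $n=4$ \cite{MY2}. The last of these grow like $r^{1+\mu}$, with $\mu\in(0,1/2)$ arbitrary. Qian-Wang-Wei \cite{QWW} recently built examples over all the Lawson cones, with gradient growth $r^\mu$ for exponents $\mu<(n-3)/2$. In the other direction, Yang \cite{Y} proved that the gradient of a nonlinear entire solution grows at least like a positive power, depending on $\Phi$.

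To our knowledge, every example found so far has polynomial growth, and those in dimensions four and five are subquadratic. For area, whether all entire minimal graphs grow polynomially is a question going back to Bombieri-Giusti \cite{BG} (see also \cite{Si1}, \cite{M2}). In the anisotropic case, the possibility of arbitrarily fast growth is raised in \cite[Section 3]{MY1}. We prove:

\begin{thm}\label{Main}
In each of the following cases there are an even, uniformly elliptic integrand $\Phi$ on $\R^{n+1}$ and a smooth function $u:\R^n\to\R$ whose graph minimizes $A_\Phi$, with the stated growth for large $r$.
\begin{enumerate}[(i)]
\item $n=4$, any $\mu\in(0,1)$: \ $\sup_{B_r}u\sim r^{1+\mu}$.
\item $n\ge5$, any $\mu\in(0,\infty)$: \ $\sup_{B_r}u\sim r^{1+\mu}$.
\item $n\ge6$: \ $\log\sup_{B_r}u\sim r^{(n-3)^2/(n+1)}$.
\end{enumerate}
The same estimates hold for $|u|$.
\end{thm}

\noindent Here $\sim$ means that the ratio lies between positive constants. The exponent in (iii) is $9/7$ when $n=6$. The range $\mu<1/2$ is the theorem of \cite{MY2}, which we quote. We expect that the range in (i) and the dimensions in (ii) and (iii) are optimal, but we do not prove this.

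The examples are modeled on a cone $\mathcal{C}\subset\R^n$ whose radial Jacobi fields are $r^{-m\pm s}$, with $m=(n-3)/2$. The leaves used in \cite{MY2} and \cite{QWW} approach $\mathcal C$ at the slower of these rates. We tune the integrand so that on one side they approach at the faster rate. (For area, Hardt-Simon \cite{HS} relate this rate to the failure of strict minimality.) The graph then looks like a Jacobi field on $\mathcal C\times\R$ that has different behaviors along the two halves of the singular axis. For $0<s<1$ this field is, up to a power of $r$, the $(1+s)$-homogeneous solution of the thin obstacle problem in \cite{CSS}. It leads to the exponent
$$\mu=\frac{m}{1-s}.$$
At $s=1$ a logarithm appears, and with it the growth in (iii).

The first step is to find the foliation by shooting, in a phase plane like that of \cite{MY1}. The second is to stack the leaves into an approximate solution and to perturb this into barriers. This follows the spirit of \cite{MY2}, and of Sz\'ekelyhidi's gluing of leaves along a cylinder \cite{Sz}. There is no odd symmetry, and our barriers are ordered only on bounded domains. The final step makes up for this with an improvement of flatness in the style of Savin \cite{Sa}, modulo vertical translations and dilations. The same two symmetries are used in Wang's uniqueness theorem for the Bombieri-De Giorgi-Giusti graph \cite{W}.

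Section \ref{Fol} contains the foliation and Section \ref{Int} the integrand. The barriers are built in Section \ref{Bar}, and the improvement of flatness is in Section \ref{Imp}. We prove Theorem \ref{Main} in Section \ref{Pf}, and list what remains open in Section \ref{Disc}.

\section{Foliation}\label{Fol}
Fix $n\ge4$, integers $k,l\ge1$ with $k+l=n-2$, and numbers
$$m=\frac{n-3}{2},\qquad s\in[0,1]\text{ with }s<m,\qquad \gamma_\pm=m\pm s,\qquad a_\pm=1\mp2s.$$
For $x=(x',x'')\in\R^{k+1}\times\R^{l+1}$ write
$$\xi=|x'|=r\cos(\pi/4+\vt),\qquad \zeta=|x''|=r\sin(\pi/4+\vt),\qquad |\vt|\le\pi/4.$$
The cone is $\mathcal C=\{\vt=0\}$. \emph{Invariant} means invariant under $O(k+1)\times O(l+1)$. The letters $c,C$ denote small and large positive constants.

\subsection{Previous Results}
Our integrands $\Phi(p,z)$ on $\R^n\times\R$ will be even in $p$ and in $z$. With $F=\Phi(\cdot,1)$, a \emph{solution} is a smooth function with
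$$\cQ u:=\operatorname{div}\nabla F(\nabla u)=0.$$
The subgraph of a solution on $\Omega$ is calibrated, so it minimizes in $\Omega\times\R$. We use the following facts about uniformly elliptic integrands.
\begin{enumerate}[(A)]
\item The Dirichlet problem for $\cQ$ is solvable on balls, and solutions satisfy an interior gradient estimate. Hence locally bounded families of solutions are precompact in $C^\infty_{loc}$ (\cite[Section 5]{Si0}).
\item Minimizing sets satisfy volume density estimates and are compact in $L^1_{loc}$. Near a smooth boundary point of the limit, the boundaries converge in $C^{1,\alpha}$ as single graphs. The last statement also holds for almost minimizers, whose competitors save at most a fixed multiple of the volume of the symmetric difference (\cite{ASS}, \cite{B}, \cite{DPM}).
\item The singular set of a minimizing boundary in $\R^n$ is $\mathcal H^{n-3}$-null \cite{ASS}.
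\end{enumerate}

\subsection{Leaves with Prescribed Decay}
\begin{prop}\label{Leaves}
There exist an invariant uniformly elliptic integrand $\Psi$ on $\R^n$, small constants $\delta_0,\vt_0>0$, and functions $W_\pm=r^{1+\gamma_\pm}\omega_\pm(\vt)$ with the following properties. The function $W_+$ is smooth on $\{r>0,\ \vt\ge-\vt_0\}$, and $W_-$ on $\{r>0,\ \vt<0\}$. They satisfy
$$|\nabla W_\pm|\sim r^{\gamma_\pm},\qquad \Psi_{ij}(\nabla W_\pm)(W_\pm)_{ij}=0.$$
Moreover $\omega_\pm'>0$ for $|\vt|<\pi/4$, and
\begin{equation}\label{omega}
|\partial_\vt^j(\omega_\pm-\vt)|\le C|\vt|^{1+\delta_0-j},\qquad j=0,1,2.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the system.} Let $P$ be a smooth diffeomorphism of $[0,\infty)$ which is a multiple of $y$ near $0$ and near $\infty$, and satisfies
$$P(y)=y^\kappa\ \text{ near }y=1,\qquad \kappa=\frac{m^2-s^2}{2m+1}>0.$$
Set $T=\frac lkP^{-1}$, define $\phi$ by $\phi(0)=1$ and $\phi'(p)/\phi(p)=T(p)/(1+pT(p))$, and let $\Psi=\zeta\phi(\xi/\zeta)$. Then
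$$\phi-p\phi'=\frac{\phi}{1+pT},\qquad \phi''=\frac{T'\phi}{(1+pT)^2}.$$
These quantities and $\phi'$ are positive for $p>0$. Near $\{\xi\zeta=0\}$, the function $\Psi^2$ is a positive definite quadratic form. So $\Psi$ is uniformly elliptic.

The hypersurface $\{\zeta=\sigma(\xi)\}$ is critical when $(\xi^k\sigma^l\phi'(\sigma'))'=l\xi^k\sigma^{l-1}\phi(\sigma')$. Put $\sigma'=P(y)$ and $q=\xi/\sigma$, and use $\log\xi$ as time. The equation becomes
\begin{equation}\label{System}
\dot y=(k+lyP(y))(q-y),\qquad \dot q=q(1-qP(y)).
\end{equation}
Exchanging $x'$ and $x''$ exchanges $k$ and $l$ and replaces $P$ by $1/P(1/y)$. Thus we can treat the two sides of $\mathcal C$ independently, and it is enough to choose $P$ on $[0,1]$.

The point $(1,1)$ is a sink with eigenvalues $-1-\gamma_\pm$. The eigendirections have slopes $dq/dy=(m\mp s)/(2m+1)$. By the Poincar\'e-Dulac theorem, there are analytic coordinates near it in which
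\begin{equation}\label{Normal}
\dot y_1=-(1+\gamma_-)y_1,\qquad \dot y_2=-(1+\gamma_+)y_2+c_0y_1^N,
\end{equation}
where $c_0=0$ unless $N=(1+\gamma_+)/(1+\gamma_-)$ is an integer. We call the analytic invariant curve $\{y_1=0\}=\{q=Q_f(y)\}$ the \emph{fast curve}.

\emph{Step 2: shooting.} Follow the unstable trajectory of the saddle $(0,0)$ into the positive quadrant. While $y<1$ it satisfies $q>y$. It also satisfies $q\le2y$, since $Z=(k+1)y-kq$ obeys $\dot Z\ge-kZ$ and so is nonnegative. The trajectory is therefore a graph $q=Q(y)$ over $(0,1)$. Once $Q$ reaches $1$ it stays above $1$. Take $y_0<1$ close to $1$, and consider the convex class of $P$ that equal $y^\kappa$ on $[y_0,1]$.

Fix $y_*\in(\frac{k}{k+1},y_0)$ and take $P=\eps y$ on $[0,y_*]$. As $\eps\to0$ we have $Q\to\frac{k+1}{k}y$ there. So $Q(y_0)>1>Q_f(y_0)$ for small $\eps$.

For the opposite inequality, fix $c_1\in(\frac{m-s}{2m+1},\frac12)$ and consider the line of slope $c_1$ through $(y_0,Q_f(y_0))$. If $P$ is replaced by the constant $P(y_0)$, then $c_1\dot y-\dot q$ is a quadratic polynomial in $y$ on this line. As $y_0\to1$ it converges to
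$$c_1(1-y)\big[(1-c_1)(k+ly)-(1-c_1+c_1y)\big],$$
and the bracket is at least $(1-2c_1)y$. For $y_0$ near $1$, the polynomial is thus decreasing in a fixed neighborhood of $1$ and positive on the rest of $[1/4,1]$. It is positive at $y_0$, where the vector field is tangent to the fast curve. Hence it is positive on $[1/4,y_0]$. This persists for any $P$ in our class that is close enough to $P(y_0)$ on $[1/4,y_0]$. Since $Q(1/4)\le1/2$ lies below the line, such a $P$ gives $Q(y_0)<Q_f(y_0)$.

In the second case the trajectory is trapped between the diagonal and the fast curve, and tends to $(1,1)$ with $y_1\ne0$. By continuity, some convex combination of the two choices gives a trajectory that joins the fast curve. We use the latter on the side $\vt>0$. On the side $\vt<0$ we use the former if $s>0$ and the latter if $s=0$.

\emph{Step 3: the functions.} Along each chosen trajectory $q$ increases from $0$ to $1$. So $P(y)$ is a function $p(q)$, which is smooth and odd near $0$. With the corresponding $\gamma=\gamma_\pm$, the function
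$$\zeta^{1+\gamma}\exp\Big(-(1+\gamma)\int_0^{\xi/\zeta}\frac{p(q)}{1-qp(q)}\,dq\Big)$$
is constant on the critical graphs given by the trajectory. By (\ref{Normal}),
$$1-qp(q)=(1+\gamma)(1-q)+O((1-q)^{1+\delta_0}),$$
and this can be differentiated. On the fast curve, $p$ extends analytically past $q=1$. Multiplying by a constant gives $W_+$, and the same construction after exchanging variables gives $-W_-$. Finally, $\omega_\pm'>0$ because $r$ increases and $|\vt|$ decreases along the leaves, at nonzero rates.
\end{proof}

\subsection{Invariant Minimizers}
Let $W_0$ equal $W_+$ in $\{\vt\ge0\}$ and $W_-$ in $\{\vt<0\}$. The bounded field $\nabla\Psi(\nabla W_0)$ is continuous away from $0$ and divergence free, so it calibrates the level sets. For the integrands of \cite{MY1}, the next lemma is \cite[Proposition 2.5]{QWW}. The last step of the proof is the same as there.

\begin{lem}\label{Classify}
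Let $E\subset\R^n$ be an invariant $A_\Psi$-minimizing set such that $E$ and its complement have positive measure. Then $\partial E$ is a level set of $W_0$.
\end{lem}

\begin{proof}
Orbits in $\{\xi\zeta>0\}$ have dimension $n-2$. By (C), $\partial E$ therefore consists of smooth curves in the open quadrant. They are critical for $\int\xi^k\zeta^l\mathfrak n(\dot\xi,\dot\zeta)$, where $\mathfrak n$ is the norm $|\dot\xi|\phi(|\dot\zeta/\dot\xi|)$ and we use arclength. The momenta $\xi^k\zeta^l\mathfrak n_1$ and $\xi^k\zeta^l\mathfrak n_2$ have the signs of $\dot\xi$ and $\dot\zeta$. They increase at the rates $k\xi^{k-1}\zeta^l\mathfrak n$ and $l\xi^k\zeta^{l-1}\mathfrak n$.

Orient a curve so that one momentum is positive somewhere. From then on $\xi^k\zeta^l\ge c$, so the curve has infinite length, and both momenta eventually become positive. The curve then solves (\ref{System}) in $(0,\infty)^2$. It is either a level set of $W_0$ or transversal to all of them, so it crosses $\mathcal C$ at most once. Say $q\le1$ eventually. Then $(y,q)$ stays in a compact subset of $(0,\infty)^2$. A periodic orbit would surround $(1,1)$, so $(y,q)\to(1,1)$ by the Poincar\'e-Bendixson theorem.

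Thus every curve has an unbounded end, and $\vt\to0$ along every unbounded end. Applying (B) and (C) to a blow-down of $E$, we see that there is only one such end. On each large sphere, $E$ or its complement therefore has the trace of a superlevel set of $W_0$. By minimality it is calibrated by the same field, so $\partial E$ is tangent to the level sets.
\end{proof}

\section{Choice of Integrand}\label{Int}
We extend $\Psi$ as in \cite[Section 3]{MY2} and \cite[Section 2.2]{QWW}. Take a smooth positive function $F_0$ that is constant on $[0,1/2]$, has $F_0''>0$ on $(1/2,\infty)$, and equals $\sqrt{1+\tau^2}$ for $\tau\ge1$. Add to $F_0(\Psi(p))$ a small multiple of a radial cutoff of $|p|^2$, so that the Hessian is positive everywhere. Let $\Phi$ be the one-homogeneous function with these values on $\{z=\pm1\}$. Near $\{z=0\}$ it equals $\sqrt{\Psi^2+z^2}$, so it is a uniformly elliptic integrand with $\Phi(\cdot,0)=\Psi$. This procedure applies to any even integrand.

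Let $\hat x=x/r$. After multiplying by a constant and rescaling $z$, we may assume that
$$\Psi_{ij}(\nu)\hat x_i\hat x_j=\Phi_{zz}(\nu,0)=1\quad\text{on }\mathcal C.$$

Points of $\R^{n+1}$ are written $(x,t)$. The anisotropic mean curvature of $\{G=0\}$ is $H(G)=\Phi_{ij}(\nabla G)G_{ij}$. It depends only on this hypersurface and on the side $\{G>0\}$, and $H(u(x)-t)=\cQ u$. For a function $h(r,t)$ we put
$$[h]=|D^2h|+|h_r|/r.$$
We drop the index $\pm$ from statements that hold for both signs.

\begin{lem}\label{Expand}
At points of $\{W(x)=h(r,t)\}$ where $|\nabla h|\le cr^\gamma$,
$$|\nabla W|\,H(W-h)=-\alpha h_{rr}-\frac\beta rh_r-\tilde\alpha h_{tt}+O\big(r^{-2\gamma}|D^2W||\nabla h|^2+r^{-\gamma}|\nabla h|[h]\big).$$
The coefficients are continuous functions of $\vt$, and
$$|\alpha-1|+|\beta-a|+|\tilde\alpha-1|\le C|\vt|^{\delta_0}.$$
Moreover $\alpha>0$ when $|\vt|<\pi/4$, and $\beta>0$ when $|\vt|=\pi/4$.
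\end{lem}

\begin{proof}
Let $\nu=\nabla W/|\nabla W|$ and expand $\Phi_{ij}$ around $(\nu,0)$. The equation for $W$ and evenness in $z$ give the formula, with
$$\alpha=\Psi_{ij}(\nu)\hat x_i\hat x_j,\qquad\tilde\alpha=\Phi_{zz}(\nu,0),\qquad \beta=r|\nabla W|\operatorname{div}\big(D^2\Psi(\nabla W)\hat x\big).$$
The last vector field is homogeneous of degree $-\gamma$ and orthogonal to $\nabla W$. It therefore equals
$$\frac{\alpha}{|\nabla W|}\Big(\hat x-(1+\gamma)\frac{\omega}{\omega'}\,r\nabla\vt\Big).$$
By (\ref{omega}) we get $\beta=(n-1-\gamma)-(1+\gamma)+O(|\vt|^{\delta_0})=a+O(|\vt|^{\delta_0})$, as well as the bounds for $\alpha$ and $\tilde\alpha$. The vectors $\nu$ and $\hat x$ are parallel only when $|\vt|=\pi/4$. There the identity $\Psi_{ijk}(\nu)\nu_k=-\Psi_{ij}(\nu)$ and the equation for $W$ give $\beta=\Delta\Psi(\nu)>0$.
\end{proof}

\section{Super and Sub Solutions}\label{Bar}
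\subsection{Model Solution}
In the half-plane $\{r\ge0\}$ let $\rho=\sqrt{r^2+t^2}$ and $\rho_\pm=\rho\pm t$, so that $\rho_+\rho_-=r^2$. The operators $\cL_\pm=\partial_r^2+\frac{a_\pm}{r}\partial_r+\partial_t^2$ satisfy $\cL_+(r^{2s}h)=r^{2s}\cL_-h$. Writing $\partial_\pm$ for derivatives in the coordinates $\rho_\pm$, we have
$$\cL_-=\frac2\rho\big(\rho_+\partial_+^2+\rho_-\partial_-^2+(1+s)(\partial_++\partial_-)\big).$$
It follows that, for either sign,
\begin{equation}\label{J}
\cJ\varphi:=\rho_\pm^{\mp s}\cL_\pm(\rho_\pm^{\pm s}\varphi)=\frac2\rho\big(\rho_+\partial_+^2+\rho_-\partial_-^2+(1+s)\partial_++(1-s)\partial_-\big)\varphi.
\end{equation}
On functions of $\rho$ alone, $\cJ=\partial_\rho^2+2\rho^{-1}\partial_\rho$. In the rest of this section $\rho$ is large.

If $s<1$, set $L=b=1$, $e_0=0$, and
$$g_-=\frac12\Big(\frac{\rho_+\rho_-^{-s}}{1+s}-\frac{\rho_-^{1-s}}{1-s}\Big).$$
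If $s=1$, set $L=\log\rho$, $b=L^{(2-m)/(2m)}$, $e_0=1/L$, and
$$g_-=b\Big(g_0-\frac{m}{m+2}L\Big),\qquad g_0=\frac{\rho_+}{4\rho_-}-\frac12\log\frac{\rho_-}{\rho}.$$
In both cases let $g_+=r^{2s}g_-$ and $v_\pm=b\rho_\pm^{\pm s}$, so that $v_+=r^{2s}v_-$. Then
\begin{equation}\label{gEq}
g_t=(1+O(e_0))v,\qquad |\cL g|\le Ce_0v/\rho.
\end{equation}
For $s<1$ this is a direct computation. For $s=1$, the function $g_0-\frac12\log\rho$ is annihilated by $\cL_-$ and has $t$-derivative $1/\rho_-$. Since $\rho\,\partial_\rho(\frac{m}{m+2}bL)=b/2$, we find
$$\partial_tg_-=\frac b{\rho_-}+g_0b_t,\qquad \cL_-g_-=g_0\cL_-b-\frac{b'}{2\rho},$$
and (\ref{gEq}) follows from $|g_0|\le C\rho/\rho_-$.

Define the sizes $\lambda_\pm(\rho)$ of the leaves, and a slowly growing factor $K(\rho)$, by
\begin{equation}\label{lambda}
\lambda_+^{1+\gamma_+}=b\rho^{1+s},\qquad \lambda_-^{1+\gamma_-}=bL\rho^{1-s},\qquad K=(1+\log L)^2.
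\end{equation}
Note that $\lambda\to\infty$ and $\lambda\le\rho^{1-c}$. We use the sign $+$ in $\Gamma_+=\{t\ge-\rho/2\}$ and the sign $-$ in $\Gamma_-=\{t\le-\rho/4\}$. In these sectors $\rho_\pm\sim\rho$, and
\begin{equation}\label{gBounds}
\begin{gathered}
v\sim b\rho^{\pm s}\le C\lambda^{1+\gamma}/\rho,\qquad \rho|\nabla v|+\rho^2[v]\le Cv,\\
|\nabla g|+\rho[g]\le C\big(\sqrt K+|\log(r/\lambda)|\big)v.
\end{gathered}
\end{equation}
Indeed, all the functions involved are smooth and even in $r$, except for $g_+$ when $s=1$. In that case
$$g_+=b\Big(\frac{\rho_+^2}{4}+\frac{r^2}{2}\log\frac{\rho_+}{\rho}-r^2\log\big(r\rho^{-2/(m+2)}\big)\Big),$$
and the last logarithm is $\log(r/\lambda_+)+O(\log L)$. This matching is the reason for our choice of $b$.

Let $\chi$ be a smooth function of $t/\rho$ with values in $[0,1]$, equal to $0$ outside $\Gamma_+$ and to $1$ outside $\Gamma_-$. Wherever the terms with nonzero coefficient make sense, put
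$$d(x,t)=\chi\,\frac{g_+-W_+}{v_+}+(1-\chi)\frac{g_--W_-}{v_-}.$$
For $\varphi(r,t)$ with $|\varphi|\le c\rho$, let $S_\varphi=\{d=\varphi\}$. Equivalently, $S_\varphi$ is given by
\begin{equation}\label{S}
\chi\omega_+(\vt)+(1-\chi)\omega_-(\vt)=w,\qquad w:=r^{-1-\gamma}h,\quad h:=g-v\varphi,
\end{equation}
where $w$ does not depend on the sign.

In $\Gamma_-$ we have $-h\sim\lambda^{1+\gamma}$. In $\Gamma_+$ we have $|h|\le C\lambda^{1+\gamma}(1+Lr^2/\rho^2)$, and $h\sim\lambda^{1+\gamma}$ when $r\le c\rho/\sqrt L$. In particular $w\ge-o(1)$ in $\Gamma_+$. We conclude that on $S_\varphi$,
\begin{equation}\label{Location}
r\ge c\lambda,\qquad |\vt|\le C\lambda/r,\qquad\text{and}\quad |\vt|\sim(\lambda/r)^{1+\gamma}\text{ over }\Gamma_-.
\end{equation}

In $\Gamma_+\cap\Gamma_-$ we have $|\vt|\sim bL\rho^{-m}$, so by (\ref{omega}) the cutoff contributes $O(\rho^{-c})$ to $d_t$. By (\ref{gEq}), $d_t=1+o(1)$ wherever $|d|=o(\rho)$. For fixed large $r$, the angle $\vt$ on $S_0$ thus increases with $t$ from $-\pi/4$ to $\pi/4$. So $S_0$ is the graph of a smooth invariant function $U$ outside a ball, and
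\begin{equation}\label{dU}
d(x,t)=(1+o(1))(t-U(x))\qquad\text{when }|t-U(x)|=o(\rho).
\end{equation}
Extend $U$ smoothly and invariantly to $\R^n$, with $U(0)=0$. We regard functions of $(r,t)$ as functions of $x$ by setting $t=U(x)$, and we let
$$\Omega_R=\{x\in\R^n:\rho(x)<R\}.$$

We also need the effect of dilations on $U$. With $p_1=(1+s)\rho_--(1-s)\rho_+$, there is $c_*>0$ such that
\begin{equation}\label{Dilation}
U-x\cdot\nabla U=L\,(c_*p_1+o(\rho)).
\end{equation}
Indeed, differentiating (\ref{S}) with $\varphi=0$ shows that the left side is $(1+o(1))\rho w_\rho/w_t$, where $\rho\partial_\rho=r\partial_r+t\partial_t$. If $s<1$, then $w$ is homogeneous of degree $-m$, and $\rho w_\rho/w_t=-mg_-/v_-=\frac{m}{2(1-s^2)}p_1$. If $s=1$, then $w=r^{-m}g_-$, and $\rho w_\rho/w_t=\frac{m^2}{m+2}L\rho_-+O(\rho)$.

\subsection{Curvature of the Perturbed Surfaces}
On $S_\varphi$ define
$$\cN(\varphi)=v^{-1}|\nabla W|\,H(\varphi-d),$$
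with the sign $+$ in $\Gamma_+$ and $-$ elsewhere. If the restriction of $d-\varphi$ to the graph of a solution has a local minimum equal to $0$, then $\cN(\varphi)\le0$ at that point. At a local maximum equal to $0$ we have $\cN(\varphi)\ge0$. We refer to this as the \emph{touching principle}.

\begin{lem}\label{Curv}
For all small $\delta>0$ the following holds. At points of $S_\varphi$ where $|\varphi|+r|\nabla\varphi|\le\eta\rho$ with $\eta\le c$,
$$\cN(\varphi)=\cJ\varphi+(\alpha-1)\varphi_{rr}+\frac{\beta-a}{r}\varphi_r+E,$$
where
$$|E|\le C\Big(\frac\lambda r\Big)^{\delta}\Big(\frac{K+|\nabla\varphi|^2}{\rho}+|\varphi_{tt}|+(\eta+\rho^{-c})[\varphi]\Big)+\frac{Ce_0}{\rho}(1+|\nabla\varphi|).$$
\end{lem}

\begin{proof}
Outside $\Gamma_+\cap\Gamma_-$ the surface is $\{W=h\}$. Let $I=\sqrt K+|\log(r/\lambda)|+|\nabla\varphi|$. By (\ref{gBounds}), $|\nabla h|\le CIv$. Also, $D^2h$ and $h_r/r$ differ from $-vD^2\varphi$ and $-v\varphi_r/r$ by $O(Iv/\rho)$. Next,
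$$r^{-\gamma}|\nabla h|\le C(\lambda/r)^\gamma(\eta+\rho^{-c}),\qquad r^{-2\gamma}|D^2W|\,v\le C(\lambda/r)^{\delta_0}/\rho.$$
The second bound uses $|D^2W_+|\le Cr^{\gamma_+-1}$, $|D^2W_-|\le Cr^{\gamma_--1}|\vt|^{\delta_0-1}$ and (\ref{Location}). Finally, (\ref{J}) and (\ref{gEq}) give
$$-v^{-1}\cL h=\cJ\varphi+O\big(e_0(1+|\nabla\varphi|)/\rho\big).$$
Insert these in Lemma \ref{Expand}. Any $\delta<\min\{\delta_0,\gamma_-\}$ absorbs the powers of $\log(r/\lambda)$.

In $\Gamma_+\cap\Gamma_-$ we have $r\sim\rho$. Solving (\ref{S}) for $\vt$ and using (\ref{omega}), we can write the surface as $\{W_+=\tilde h\}$ with
$$\rho^{-1}|\nabla(\tilde h-h)|+[\tilde h-h]\le\rho^{-c}v\,(\rho^{-1}+[\varphi]).$$
The additional error has the stated form when $\delta$ is small.
\end{proof}

Fix such a $\delta$, with $\delta<2-2s$ if $s<1$. The error above is largest where $r\sim\lambda$. The next lemma removes it.

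\begin{lem}\label{Corr}
Let $M(\tau),\lambda(\tau)>0$ satisfy $|\tau^jM^{(j)}|\le CM$ and $|\tau^j\lambda^{(j)}|\le C\lambda$ for $j=1,2$, and let $N=\tau/\lambda\ge2$. There is a smooth function $\Theta(r,\tau)$ on $\{r>0\}$, vanishing for $r\ge\tau N^{-1/2}$, such that
$$[\Theta]\le CM,\qquad \tau^{-2}|\Theta|+\tau^{-1}|\nabla\Theta|+|\Theta_{\tau\tau}|\le CMN^{-1/2}.$$
Whenever $r\ge c\lambda$ and $|\vt|\le C\lambda/r$, it satisfies
$$\alpha\Theta_{rr}+\frac\beta r\Theta_r\ge M\big((\lambda/r)^\delta-C\eps_N\big),$$
where $\eps_N=N^{-\delta/4}$ if $s<1$, and $\eps_N=1/\log N$ if $s=1$.
\end{lem}

\begin{proof}
Let $z=r/\lambda$. Let $\delta'=\delta$ if $s<1$ and $\delta'=0$ if $s=1$. For $\psi(z)=C_2z^{-\delta'}\exp(-C_1z^{-\delta})$ we have
$$\alpha(z\psi)'+\beta\psi=\psi\big[(1-\delta')\alpha+\beta+C_1\delta\alpha z^{-\delta}\big].$$
Near $|\vt|=\pi/4$ the bracket is at least $\beta\ge c$. Elsewhere $\alpha\ge c$, so for $C_1$ large the bracket is at least $1+a-\delta'+z^{-\delta}$. Here $1+a-\delta'$ is nonnegative, and positive if $s<1$. For $C_2$ large, the whole expression is therefore at least $z^{-\delta}$.

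Let $\chi_0$ be a cutoff equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. Define $\Theta$ to vanish for large $r$ and to satisfy
$$\Theta_r=Mr\,\psi(z)\,\chi_0(\log z/\log N).$$
The cutoff matters only where $z\ge N^{1/4}$, and there it costs at most $CM\eps_N$. The upper bounds follow by integrating in $r$.
\end{proof}

We now fix the accuracy at which we work:
$$e(\rho)=\rho^{-\delta_1}\ \text{ if }s<1,\qquad e(\rho)=(\log\rho)^{-1/2}\ \text{ if }s=1.$$
Here $\delta_1>0$ is small compared with the exponents in all errors of the form $\rho^{-c}$, none of which depend on $\delta_1$. These errors, and also $Ke_0$, are then $o(e)$.

Let $\Theta$ be given by Lemma \ref{Corr} in $\{\pm t>0\}$, with $\tau=|t|$, $\lambda=\lambda_\pm(\tau)$ and $M=C_*K(\tau)/\tau$. Extend it by zero to $\{r\ge|t|\}$. Then
\begin{equation}\label{ThetaSmall}
\rho^{-1}|\Theta|+|\nabla\Theta|+\rho|\Theta_{tt}|=o(e).
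\end{equation}

\begin{prop}\label{Barrier}
If $C_*$ is large, then for each $T>1$ there is $\rho_T$ with the following property. Suppose that at a point $(r,t)$,
$$\rho\ge\rho_T,\qquad\rho^{-1}|\varphi|+|\nabla\varphi|+\rho[\varphi]\le Te,\qquad \rho\,\cJ\varphi\ge e/T.$$
Then over this point
$$\cN(\varphi+\Theta)\ge\frac{e}{2T\rho},\qquad \cN(-\varphi-\Theta)\le-\frac{e}{2T\rho}.$$
\end{prop}

\begin{proof}
Apply Lemma \ref{Curv} with $\eta=(T+1)e$. By (\ref{ThetaSmall}) and $eK\to0$, both $\cN(\varphi+\Theta)$ and $-\cN(-\varphi-\Theta)$ are at least
$$\cJ\varphi+\alpha\Theta_{rr}+\frac\beta r\Theta_r-C\frac K\rho\Big(\frac\lambda r\Big)^\delta-o(e/\rho).$$
For large $\rho$, the constant $C$ is independent of $T$ and $C_*$. Where $r\ge|t|$, the terms after the first are $o(e/\rho)$. Where $r\le|t|$, Lemma \ref{Corr} shows that their sum is at least $-o(e/\rho)$ once $C_*$ is large.
\end{proof}

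\subsection{Maximum Principle}
These barriers are only available outside a compact set. We cross that set by an energy argument.

Let $\Omega$ be a smooth invariant open set with $\Omega_R\subset\Omega\subset\Omega_{2R}$. Such sets exist by Sard's theorem. Given smooth invariant data $u_0$, a \emph{generalized solution} is an invariant minimizer in $BV(\Omega)$ of
$$\mathcal E(u)=\int_\Omega F(Du)+\int_{\partial\Omega}|u-u_0|\Psi(\nu).$$
One exists by the direct method and averaging, and truncation shows that $u\le\max u_0$. As for area \cite[Chapter 14]{G}, it is a smooth solution in $\Omega$. Indeed, on an interior ball, (A) and approximation of the trace give a smooth minimizer with the same data, and strict convexity forces its gradient to equal $Du$. Conversely, an invariant solution that is smooth on $\overline\Omega$ is a generalized solution for its own boundary values.

\begin{prop}\label{MaxPr}
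As $R\to\infty$, generalized solutions satisfy
$$\sup_\Omega|u-U|\le\sup_{\partial\Omega}|u_0-U|+o(Re(R)),$$
uniformly in $\Omega$, $u_0$ and $u$.
\end{prop}

\begin{proof}
Fix $\eps>0$. Outside a ball, $S_{-\eps\rho e-\Theta}$ is the graph of a function
$$V=U-(\eps+o(1))\rho e,$$
which we extend smoothly and invariantly to $\R^n$. Since $\rho\cJ(\rho e)\ge e$, Proposition \ref{Barrier} gives
\begin{equation}\label{Strict}
\cQ V\le-c_\eps\, r^{-\gamma}ve/\rho\qquad\text{outside a closed ball }B.
\end{equation}
We claim that, for large $R$, $u_0\le V$ implies $u\le V+C_\eps$. Subtracting a constant from $u$ then gives $u-U\le\sup(u_0-U)+3\eps Re(R)+C_\eps$. The lower bound is proved in the same way, and $\eps$ is arbitrary, so the claim suffices.

For $\tau\ge0$ let $\psi=(u-V-\tau)_+$. Convexity and $|\nabla F\cdot\nu|\le\Psi(\nu)$ give
$$0\le\mathcal E(u-\psi)-\mathcal E(u)\le-\int_\Omega\nabla F(\nabla V)\cdot\nabla\psi-\int_{\partial\Omega}\psi\,\Psi(\nu)\le\int_\Omega\psi\,\cQ V.$$
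Hence $T=\sup(u-V)$, if positive, is attained in $B$. Taking $\tau=0$, we get
\begin{equation}\label{Mass}
\int_{\{u-V>T/2\}}|\cQ V|\le3\int_B|\cQ V|.
\end{equation}

Suppose that $T_j\to\infty$ along a sequence $u_j$. Since $u_j\le\max_{\partial\Omega_j}V$, the domains exhaust $\R^n$. By (B), a subsequence of the subgraphs of $u_j-T_j/2$ converges to a minimizing subgraph, of a function $u_\infty:\R^n\to[-\infty,\infty]$. Its downward translates converge to $E\times\R$, where $E=\{u_\infty=+\infty\}$. So $E$ is an invariant $A_\Psi$-minimizer. It has positive measure by the density estimates, because $\max_B(u_j-T_j/2)\to\infty$. By (\ref{Mass}) and Fatou's lemma, $\int_E|\cQ V|<\infty$.

By Lemma \ref{Classify}, $E$ contains $\{W_0>C\}$ or $\{W_0<-C\}$ for some $C$. Consider the parts of the graph of $V$ over
$$\{\rho/\log\rho<r<2\rho/\log\rho,\ \pm t>0\}.$$
There $\pm W_0\to\infty$ and $\vt\to0$, and the measure $dx$ is comparable to $r^{n-2-\gamma}v\,dr\,dt$. By (\ref{Strict}),
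$$|\cQ V|\,dx\ge c\,r^av^2\frac e\rho\,dr\,dt\ge c\,b^2e\,(r/\rho)^a\,dr\,dt.$$
This has infinite integral over each of the two regions, a contradiction.
\end{proof}

\section{Improvement of Flatness}\label{Imp}
Write $u_\Lambda=\Lambda u(\cdot/\Lambda)$. The goal of this section is:

\begin{prop}\label{Improve}
There are $\theta\in(0,1/16)$ and $C_0$ such that the following holds for all large $R$. Let $u$ be an invariant solution in $\Omega_R$ with $|u-U|\le Re(R)$. Then there are constants $\Lambda$ and $\tau$ such that
$$|\Lambda-1|\le C_0\frac{e(R)}{L(R)},\qquad |u_\Lambda-\tau-U|\le\theta R\,e(\theta R)\ \text{ in }\Omega_{\theta R}.$$
\end{prop}

Consider any sequence $u_j$ of such solutions with $R_j\to\infty$. Put $e_j=e(R_j)$ and
$$X_j(x)=\frac{(|x|,u_j(x))}{R_j},\qquad f_j(x)=\frac{d(x,u_j(x))}{R_je_j},\qquad D=\{r\ge0,\ 0<\rho<1\}.$$
While $X_j$ stays in a compact subset of $D$, (\ref{dU}) gives
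\begin{equation}\label{fj}
X_j=\frac{(|x|,U)}{R_j}+o(1),\qquad f_j=\frac{u_j-U}{R_je_j}+o(1).
\end{equation}
A \emph{test function} is a smooth function of $(r,t)$ that is even in $r$. For such a function, $\cJ\varphi$ is continuous up to $\{r=0\}$ in $D$. Viscosity sub- and supersolutions of $\cJ f=0$ are defined using these test functions at all points of $D$, \emph{including those with $r=0$}.

\subsection{Compactness}
\begin{lem}\label{Compact}
After passing to a subsequence, there is a continuous viscosity solution $f$ on $D$ such that $|f|\le1$ and $f_j-f(X_j)\to0$, uniformly while $X_j$ stays in a compact subset of $D$.
\end{lem}

\begin{proof}
\emph{Step 1: away from the axis.} Take a small square centered at $(r_0,t_0)\in D$ with $r_0>0$, of side $2\eps$, and rescale by $1/R_j$. Over this square, the graph of $u_j$ lies between the vertical cylinders over $\{U=R_j(t_0\pm2\eps)\}$. These converge in $C^2$ to $\mathcal C\times\R$, and the graph minimizes between them. Cutting off a competitor along the cylinders costs at most a fixed multiple of the volume removed. So the graphs bound almost minimizers in a fixed neighborhood of $\mathcal C\times\R$, and by (B) they converge graphically.

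In the original scale, the graph is thus $\{W_+=h_j(r,t)\}$, with $|\vt|\le R_j^{-c}$ and $|h_j|\le CLR_jv_+$. The function $h_j$ solves a quasilinear elliptic equation that is also solved by $0$. Schauder estimates and Lemma \ref{Expand} give $|\cL_+h_j|\le R_j^{-1-c}v_+$. By (\ref{omega}), on the graph we have
$$d=(g_+-h_j)/v_++O(R_j^{1-c}).$$
Hence the functions $(g_+-h_j)(R_j\,\cdot)/(b(R_j)R_j^{1+s}e_j)$ are locally bounded, and by (\ref{gEq}) their images under $\cL_+$ tend to zero. A subsequence converges locally uniformly in $D\cap\{r>0\}$ to a function $\rho_+^sf$ with $\cJ f=0$. There $f_j-f(X_j)\to0$.

\emph{Step 2: relaxed limits.} As in \cite{BP}, let $\overline f(X)$ and $\underline f(X)$ be the largest and smallest subsequential limits of $f_j(x_j)$, over sequences with $X_j(x_j)\to X\in D$. Both are bounded by $1$, and both equal $f$ when $r>0$.

Suppose that $\overline f-\varphi$ has a strict local maximum at $X$, and that $\cJ\varphi(X)<0$. By (\ref{ThetaSmall}), the function $f_j-\varphi(X_j)+\Theta(R_jX_j)/(R_je_j)$ has, along a subsequence, local maxima $c_j=O(1)$ at points where $X_j\to X$. For $\varphi_j=R_je_j(\varphi(\cdot/R_j)+c_j)$, the touching principle gives $\cN(\varphi_j-\Theta)\ge0$. This contradicts Proposition \ref{Barrier}. So $\overline f$ is a subsolution, and likewise $\underline f$ is a supersolution. It remains to prove that $\overline f=\underline f$ at each point $X_0=(0,t_0)\in D$.

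\emph{Step 3: the case $s<1$ or $t_0<0$.} Here $a>-1$. For a small fixed $\eps_1$ and all small $\eps$, the function
$$\varphi=\frac12+\frac{r^2}{2\eps_1^2\eps^2}-\frac{(t-t_0)^2}{\eps^2}$$
satisfies $\cJ\varphi>0$ in the box $\{r\le\eps_1\eps,\ |t-t_0|\le\eps\}$. It is at most $1$ there, and nonpositive when $|t-t_0|=\eps$.

Let $c_1=\inf\underline f$ and $c_1+\Delta=\sup\overline f$, taken over $B_{2\eps}(X_0)$. Suppose that $f(\eps_1\eps,t_0)\ge c_1+\Delta/2$; the other case is symmetric. The interior Harnack inequality gives $f\ge c_1+c\Delta$ on the side $r=\eps_1\eps$ of the box, with $c$ independent of $\eps$. By Step 2, $\underline f\ge c_1+c\Delta\varphi$ in the box. So $\Delta$ drops by a fixed factor on passing to $B_{\eps_1\eps/2}(X_0)$. Iterating gives $\overline f(X_0)=\underline f(X_0)$.

\emph{Step 4: the case $s=1$ and $t_0>0$.} Now $a=-1$, and we work outward from the scale $\lambda=\lambda_+(R_jt_0)$. Let $\hat\rho$ be the distance from $(r,t)$ to $R_jX_0$. For $N_1$ large and $\eps$ small, define on $\{N_1\lambda\le\hat\rho\le\eps R_j\}$
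$$\varphi_0=-R_je_j\Big(\frac{\hat\rho}{\eps R_j}\Big)^{1/2},\qquad M_0(\hat\rho)=\frac{|\varphi_0|}{\hat\rho^{2}}\ge\frac{e_j}{R_j}.$$
Since $\cL_+\hat\rho^{1/2}=-\frac14\hat\rho^{-3/2}$, we have $\cJ\varphi_0\ge M_0/8$. We also have
$$[\varphi_0]\le CM_0,\qquad r|\nabla\varphi_0|\le R_je_j,\qquad |\nabla\varphi_0|^2\le R_je_jM_0.$$
Let $\Theta'$ be given by Lemma \ref{Corr} with $\tau=|t-R_jt_0|$, the constant $\lambda$, and $M$ a large fixed multiple of $M_0(\tau)$. We extend it by zero to $\{\tau\le\hat\rho/2\}$, where $\lambda/r\le2/N_1$. Fix $c_2\in(0,1]$. Lemma \ref{Curv}, used as in Proposition \ref{Barrier}, gives for bounded $c'$
\begin{equation}\label{Point}
\cN\big(c_2(\varphi_0+\Theta')+\Theta+c'R_je_j\big)\ge c_2M_0\Big(\frac18-\frac{C}{\log N_1}-o(1)\Big).
\end{equation}
The opposite inequality holds with all signs reversed. Fix $N_1$, independently of $\eps$ and $c_2$, so that the right side is positive for large $j$ and $|\Theta'|\le|\varphi_0|/2$.

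Regard $f_j$ as a function on the graph. Take any subsequence along which its infimum and supremum over $\{\hat\rho\le\eps R_j\}$ converge, to $c_1$ and $c_1+\Delta$ with $\Delta>0$. Up to symmetry and a further subsequence, $f_j\ge c_1+\Delta/2$ at some point of $\{\hat\rho\le N_1\lambda\}$.

On $\{\hat\rho\le3N_1\lambda\}$ the graph satisfies $W_+=g_+-v_+d=(1+o(1))\lambda^{1+\gamma_+}$. Translate it vertically and rescale by $1/\lambda$. It then minimizes in a fixed neighborhood of the cylinder $\{W_+=1\}\times\R$, and converges smoothly to this cylinder by (B). In this region $f_j$ is, up to $o(1)$, an affine function of $W_+$, by (\ref{gBounds}). The difference between the graph and a nearby cylinder $\{W_+=\mathrm{const.}\}$ solves a linear uniformly elliptic equation. The Harnack inequality for this difference gives
$$f_j\ge c_1+c_2\quad\text{on }\{\hat\rho\le N_1\lambda\},\qquad c_2=c(N_1)\Delta,$$
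for large $j$. Consequently
$$f_j\ge c_1+\frac{c_2}{2}+\frac{c_2(\varphi_0+\Theta')+\Theta}{R_je_j}-o(1)$$
on the boundary of $\{N_1\lambda\le\hat\rho\le\eps R_j\}$. By (\ref{Point}) and the touching principle, this holds inside as well. So $f_j\ge c_1+c_2/4-o(1)$ on $\{\hat\rho\le\eps R_j/36\}$.

We have shown that $\limsup_j\operatorname{osc}_{\{\hat\rho\le\eps R_j\}}f_j$ drops by a fixed factor when $\eps$ is divided by $36$. It therefore tends to zero with $\eps$. Together with Step 1, this gives $\overline f(X_0)=\underline f(X_0)$.
\end{proof}

\subsection{Linear Problem}
\begin{lem}\label{Linear}
Let $f$ be a continuous viscosity solution on $D$ with $|f|\le1$. There are $c_0,c_1\in\R$ with $|c_0|+|c_1|\le C$ such that
$$|f-c_0-c_1p_1|\le C\rho^2\quad\text{for }\rho\le1/4.$$
The constant $C$ depends only on $s$.
\end{lem}

\begin{proof}
The operator $\rho\cJ$ lowers the degree of homogeneous polynomials in $\rho_+,\rho_-$ by one. So it annihilates a nonzero one, $p_i$, of each degree $i$. For $i=1$ we take the $p_1$ defined above. Let $p=\sum q_i$ be a finite sum, where $q_i$ is a multiple of $p_i$. The function $\rho^{-1/2}$ is a strict supersolution that blows up at $0$. Adding small multiples of it to $p$ shows that
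$$\sup_{0<\rho\le1/2}|f-p|\le\max_{\rho=1/2}|f-p|.$$
Taking $f=0$, we see that the restrictions of the $p_i$ to $\{\rho=1/2\}$ are linearly independent. They therefore span the polynomials in $z=t/\rho\in[-1,1]$. By Weierstrass' theorem, $f$ is a uniform limit of such sums $p$ on $\{0<\rho\le1/2\}$. We have $|q_0|\le\|p\|$, where $\|\cdot\|$ is the maximum on $\{\rho=1/2\}$. It thus suffices to show that $\|q_i\|\le Ci^6\|p\|$ for $i\ge1$.

As functions of $z$, the $q_i$ solve the Jacobi equation
$$\big((1-z^2)\varpi q_i'\big)'+i(i+1)\varpi q_i=0,\qquad \varpi=\Big(\frac{1+z}{1-z}\Big)^s.$$
If $s<1$, they are orthogonal for the weight $\varpi$. If $s=1$, those with $i\ge1$ vanish at $z=1$ and are again orthogonal. In both cases, Markov's inequality $\|q_i'\|\le i^2\|q_i\|$ gives
$$c\,i^{-4}\|q_i\|^2\le\int q_i^2\varpi=\int(p-p|_{z=1})\,q_i\varpi\le Ci^2\|p\|\,\|q_i\|.\qedhere$$
\end{proof}

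\begin{proof}[{\bf Proof of Proposition \ref{Improve}:}]
Let $C$ be the constant in Lemma \ref{Linear}. Take $C_0=C/c_*$, and $\theta<1/16$ with $4C\theta\le1/2$. Suppose that the conclusion fails along a sequence $u_j$ with $R_j\to\infty$. Let $f,c_0,c_1$ be given by the two lemmas, and set
$$\Lambda_j=1-\frac{c_1e_j}{c_*L(R_j)}.$$
By (\ref{Dilation}), $|x\cdot\nabla U|\le CL\rho$ for large $|x|$. So on $\Omega_{4\theta R_j}$, dilating $x$ by a factor between $1$ and $1/\Lambda_j$ moves $(|x|,U)$ by $o(R_j)$. In particular, $(u_j)_{\Lambda_j}$ is defined there.

We have $\partial_\Lambda U_\Lambda=(U-x\cdot\nabla U)(\cdot/\Lambda)$. On $\{\theta R_j\le\rho\le2\theta R_j\}$, with $X=(|x|,U)/R_j$, equations (\ref{Dilation}) and (\ref{fj}) therefore give
$$\frac{U_{\Lambda_j}-U}{R_je_j}=-c_1p_1(X)+o(1),\qquad \frac{(u_j)_{\Lambda_j}-U_{\Lambda_j}}{R_je_j}=f(X)+o(1).$$
On this set we thus have
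$$|(u_j)_{\Lambda_j}-c_0R_je_j-U|\le(\theta/2+o(1))R_je_j.$$
Proposition \ref{MaxPr} extends the bound to $\Omega_{\theta R_j}$. Since $e$ is decreasing, this is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{Pf}
\begin{proof}[{\bf Proof of Theorem \ref{Main}:}]
Let $R_i=\theta^{-i}R_0$. The function $e/L$ is $\rho^{-\delta_1}$ or $(\log\rho)^{-3/2}$. So $\sum_ie(R_i)/L(R_i)$ is as small as we like when $R_0$ is large.

For each $N$, take a generalized solution $u^N$ with data $U$ on a smooth invariant set between $\Omega_{R_N}$ and $\Omega_{2R_N}$. By Proposition \ref{MaxPr}, $|u^N-U|\le R_Ne(R_N)$. Apply Proposition \ref{Improve} repeatedly, and subtract a constant so that $u^N(0)=0=U(0)$. We obtain $\Lambda_{N,i}\in[1/2,2]$ such that
$$|(u^N)_{\Lambda_{N,i}}-U|\le2R_ie(R_i)\ \text{ in }\Omega_{R_i},\qquad 0\le i\le N.$$
The $u^N$ are thus locally uniformly bounded. By (A), a subsequence converges to an entire solution $u$. For some $\Lambda_i\in[1/2,2]$ it satisfies
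\begin{equation}\label{Final}
|u_{\Lambda_i}-U|\le2R_ie(R_i)\ \text{ in }\Omega_{R_i},\qquad i\ge0.
\end{equation}

On a large sphere $\partial B_r$, the extreme values of $U$ are attained at $\vt=\pm\pi/4$, where $r\sim\lambda_\pm(|U|)$. Let $\mathcal M(r)=\max_{\overline{B_r}}\rho$. By (\ref{lambda}), $\mathcal M(r)\sim\sup_{B_r}(-U)$, and
$$\mathcal M(r)\sim r^{1+\frac{m}{1-s}}\ \text{ if }s<1,\qquad \log\mathcal M(r)\sim r^{\frac{2m^2}{m+2}}\ \text{ if }s=1.$$
Use (\ref{Final}) with the least $i$ such that $R_i>\mathcal M(r)$. The error is $o(\mathcal M(r))$, so
$$\sup_{B_{r/2}}|u|\le C\mathcal M(r),\qquad \sup_{B_{2r}}(-u)\ge c\,\mathcal M(r).$$
The solution $-u$ therefore has the growth displayed for $\mathcal M$, and its graph minimizes $A_\Phi$.

For $n=4$ we may take any $s\in[0,1/2)$, and $\mu=m/(1-s)$ runs over $[1/2,1)$. The examples of \cite{MY2}, which are odd across $\mathcal C$ and have even integrands, cover $(0,1/2)$. This proves (i).

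For $n=5$ we may take any $s\in[0,1)$, and $\mu$ runs over $[1,\infty)$. An example in $\R^n$ gives one in $\R^{n+1}$, by adding a dummy variable and extending the integrand in the new direction as in Section \ref{Int}. Together with (i), this proves (ii).

For $n\ge6$ we have $m>1$, so we may take $s=1$. Since $2m^2/(m+2)=(n-3)^2/(n+1)$, this proves (iii).
\end{proof}

\section{Discussion}\label{Disc}
\subsection{Upper Bounds}
The restriction $s<m$ says that $\kappa>0$, and for our cones it is forced by the smoothness of the integrand. This is why the construction stops at $\mu=1$ in $\R^4$, and reaches every power but nothing faster in $\R^5$. We conjecture that no entire solution in $\R^4$ satisfies $\sup_{B_r}|u|\sim r^{1+\mu}$ with $\mu\ge1$, and that invariant solutions in $\R^5$ grow polynomially. Neither statement is proved here. One obstacle to the first is that, without symmetry, blow-downs are not known to be cones.

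\subsection{The Area Functional}
Theorem \ref{Main} does not decide whether entire minimal graphs have polynomial growth. It shows that a proof would have to use more than uniform ellipticity. It also suggests looking for faster growth over area-minimizing cones that are strictly minimizing on one side only. We know of no such cone.

\end{document}
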